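\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.54cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Ma}{\mathrm{Mass}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Longest self-avoiding paths and longest crossings\\ in critical planar percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-1.2cm}
\noindent{\bf Abstract.}
Declare each site of the triangular lattice open with probability $1/2$, independently, and let $L_n$ be the length of a longest self-avoiding open path in a box of radius $n$. The growth exponent of $L_n$ is at least $4/3$, the exponent of the lowest crossing, and at most $d_B=1.643\ldots$, the dimension of the backbone. We prove that both inequalities are strict: for some $\delta>0$, almost surely $n^{4/3+\delta}<L_n<n^{d_B-\delta}$ for all large $n$.

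The lower bound also holds, with probability tending to one, for the longest open crossing of the box, given that there is a crossing. Thus the longest crossing exceeds the lowest one by a power of $n$.

\section{Introduction}

We consider critical site percolation on the triangular lattice. The sites are the points of $\Z^2$, and two sites are adjacent if they differ by $\pm(1,0)$, $\pm(0,1)$ or $\pm(1,-1)$. Each site is open or closed with probability $1/2$, independently of the others. We write $|x|$ for the maximum norm, $\Lambda(x,r)=\{y:|y-x|\le r\}$ and $\Lambda_n=\Lambda(0,n)$. Paths and circuits are always self-avoiding, and their length is their number of sites. Let $L_n$ be the largest length of an open path in $\Lambda_n$. A statement holds \emph{eventually} if, almost surely, it fails for only finitely many $n$.

In the physics literature the longest path has an exponent of its own, $L_n\approx n^{d_{\max}}$. It appears as a limiting case in the theory of nonlinear resistor networks~\cite{BMHA}, and Janssen and Stenull~\cite{JS} computed it to two-loop order near six dimensions. We settle the question of whether, in the plane, it differs from the two known exponents that enclose it.

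The exponent above it is that of the backbone. Say that a site $u$ has \emph{two arms to distance $n$} if there are two open paths from $u$ to sites at distance $n$ from $u$ that share only $u$. Let $\rho(n)$ be the probability of this event, and put $m(n)=n^2\rho(n)$. This is the order of the expected size of the backbone in $\Lambda_n$. Nolin, Qian, Sun and Zhuang~\cite{NQSZ} proved that
\begin{equation}\label{dB}
m(n)=n^{d_B+o(1)},\qquad d_B=1.6433\ldots
\end{equation}
A site on an open path has two arms along the path, so the backbone gives an upper bound for $L_n$. To our knowledge no better upper bound was known.

\begin{theorem}\label{thm:upper}
For some $\delta>0$, eventually $L_n<n^{d_B-\delta}$.
\end{theorem}

The exponent below it is that of the lowest open left-right crossing of $\Lambda_n$, whose expected length is $n^{4/3+o(1)}$ by a theorem of Morrow and Zhang~\cite{MZ}. Kesten and Zhang~\cite{KZ} asked whether the shortest crossing is much shorter than the lowest. Damron, Hanson and Sosoe proved that it is~\cite{DHS1}, and later that it is shorter by a power of $n$~\cite{DHS3}. In~\cite[Remark~6]{DHS2} they turn to the opposite direction. They point out that longer paths are hard to exhibit, and note that their method can be modified to show that the longest crossing exceeds the lowest by a factor $(\log n)^c$. Their setting is bond percolation on the square lattice; we know of no larger gain in either model. We obtain a power of $n$.

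\begin{theorem}\label{thm:lower}
For some $\delta>0$, eventually $L_n>n^{4/3+\delta}$. Moreover, given that $\Lambda_n$ has an open left-right crossing, the conditional probability that it has one of length greater than $n^{4/3+\delta}$ tends to $1$.
\end{theorem}

Together the theorems say that, almost surely,
\[
\frac43<\liminf_{n\to\infty}\frac{\log L_n}{\log n}\le\limsup_{n\to\infty}\frac{\log L_n}{\log n}<d_B .
\]
We do not prove that the limit exists, and we do not estimate $\delta$.

Section~\ref{sec:arms} collects the percolation estimates that we need. Theorem~\ref{thm:upper} is proved in Section~\ref{sec:upper}. There we find, at a positive proportion of scales, three pieces of backbone of which a path can visit at most two. Theorem~\ref{thm:lower} is proved in Section~\ref{sec:lower}, by attaching long detours to an innermost circuit at many scales.

\section{Arm events and extremal circuits}\label{sec:arms}

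The letters $c,C$ denote positive constants that may change from line to line, and $f\asymp g$ means $cg\le f\le Cg$. For $1\le r\le R$ let $A(x;r,R)=\{y:r\le|y-x|\le R\}$. Let $\rho(r,R)$ be the probability that two disjoint open paths cross $A(0;r,R)$. For $j=3,4$ let $\pi_j(r,R)$ be the probability that it is crossed by $j-1$ disjoint open paths and a closed path. We use the following known facts; see~\cite{Nolin} for background.

\begin{enumerate}
\item[(F1)] \emph{Russo--Seymour--Welsh and Harris inequalities.} A rectangle of bounded aspect ratio has a crossing of a given colour in a given direction with probability at least $c$. The same holds for circuits in annuli whose ratio of radius to width is bounded. Increasing functions are positively correlated, and so are decreasing ones.

\item[(F2)] \emph{Quasi-multiplicativity}~\cite[Proposition~12]{Nolin}. We have $\rho(r,R)\asymp\rho(R)/\rho(r)$ and $\rho(2r)\asymp\rho(r)$.

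\item[(F3)] \emph{Arm exponents.} We have $\pi_3(r,R)\asymp(r/R)^{2/3}$ and $\pi_4(r,R)\asymp(r/R)^{5/4}$. The exponents are from~\cite{SW}. This form follows from the up-to-constants estimates of~\cite{DGLZ}, with quasi-multiplicativity and colour switching~\cite{Nolin}.

\item[(F4)] \emph{Extremal crossings.} Let $\lambda$ be the lowest open horizontal crossing of a rectangle. The event $\{\lambda=\lambda_0\}$ depends only on the sites of the rectangle on or below $\lambda_0$. Every site of $\lambda$ is joined to the bottom side by a path in the rectangle whose other sites are closed. The analogous statements hold for the innermost open circuit of an annulus.
\end{enumerate}

To \emph{refresh} the configuration at $\lambda$ is to replace the states of the sites on and below (or inside) $\lambda$ by new independent ones. By (F4), the refreshed configuration is a critical percolation, independent of $\lambda$ and of the discarded states.

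Since $\rho(r,R)\ge\pi_3(r,R)$, facts (F2) and (F3) give
\begin{equation}\label{growth}
m(r)\le C(r/R)^{4/3}\,m(R)\qquad\text{for }1\le r\le 2R .
\end{equation}

\begin{lemma}\label{lem:second}
In a square of side $s$, let $X$ be the number of sites with two arms to distance $s$. Then $\E X^2\le Cm(s)^2$.
\end{lemma}

\begin{proof}
Suppose that $u$ and $v$ are both counted and $d=|u-v|\ge1$. Then each has two arms to distance $\lfloor d/3\rfloor$, and if $2d<s$ there are two disjoint open crossings of $A(u;2d,s)$. These events are independent. Hence the probability is at most $C\rho(d)\rho(s)\le C\rho(s)^2(s/d)^{2/3}$. Summing over $u\ne v$ gives $Cm(s)^2$, and the diagonal contributes $m(s)\le Cm(s)^2$.
\end{proof}

The next estimate is the usual three-arm lower bound (compare~\cite{MZ,DHS1}), stated for a box in place of a site.

\begin{lemma}\label{lem:hit}
Let $\lambda$ be the innermost open circuit around $\Lambda_{2n}$ in $\Lambda_{4n}\setminus\Lambda_{2n}$, with $\lambda=\emptyset$ if there is none. If $5n/2\le|x|\le7n/2$ and $10\le R\le n/100$, then
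\[
\PP\big(\lambda\cap\Lambda(x,R)\ne\emptyset\big)\ge c(R/n)^{2/3}.
\]
\end{lemma}

\begin{proof}
We use the arm separation theorem~\cite{Kesten}, \cite[Theorem~11]{Nolin}. It states that an arm event loses only a constant factor in probability if the arms are required to be well separated and to land in prescribed disjoint macroscopic intervals of the two boundaries. Such arms can be prolonged along disjoint corridors of bounded aspect ratio at a further constant cost.

Apply this to two open arms and a closed arm in $A(x;R,n/4)$. Prolong the closed arm to $\Lambda_{2n}$. Join the open arms to each other inside $\Lambda(x,R)$, and also around $\Lambda_{2n}$, to form an open circuit in $\Lambda_{4n}\setminus\Lambda_{2n}$. The resulting event has probability at least $c\pi_3(R,n/4)$. On it, the closed arm lies inside $\lambda$, whereas the open circuit lies on or outside $\lambda$. Both meet $\Lambda(x,R)$, so $\lambda$ does too.
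\end{proof}

\section{Longest paths and the backbone}\label{sec:upper}

Put $M=101$. Let $S$ be a square of side $s=M^k$, and let $S^*$ be the concentric square of side $3s$. An open path is \emph{admissible} if both its ends lie outside $S^*$. Let $\ell(S)$ be the largest number of sites of $S$ on an admissible path, or $0$ if there is no such path. We shall establish the following bound.

\begin{theorem}\label{thm:ell}
There is $\eps\in(0,1/3]$ such that $\E\,\ell(S)\le Cm(s)s^{-\eps}$ for all $k\ge0$.
\end{theorem}

Cut $S$ into $M^2$ equal squares, its \emph{children}, and continue until single sites are reached. This gives a tree of squares, in which a square of side $M^j$ has \emph{level} $j$. We first deduce Theorem~\ref{thm:upper}.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Take $S\supseteq\Lambda_n$ with $k$ minimal, and let $\gamma$ be an open path in $S$. Every site of $\gamma$, with at most $18$ exceptions, lies in a maximal square $Q$ of the tree such that $Q^*$ contains neither end of $\gamma$. If $P$ is the parent of such a square, then $P^*$ contains an end. So there are at most $18M^2$ maximal squares at each level, and
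\[
L_n\le 18+18M^2\sum_{j<k}\ \max_{Q\text{ of level }j}\ell(Q).
\]
There are $q^2$ squares of level $j$, where $q=M^{k-j}$. We bound the maximum in two ways: by the sum, using Theorem~\ref{thm:ell}, and by the square root of the sum of squares, using Lemma~\ref{lem:second}. With~\eqref{growth}, this shows that its expectation is at most
\[
Cm(s)\,q^{-4/3}\min\{q^2M^{-\eps j},\,q\}\le Cm(s)\min\{qs^{-\eps},\,q^{-1/3}\}\le Cm(s)\,s^{-\eps/5}q^{-1/15}.
\]
Summing over $j$ gives $\E L_n\le Cm(n)n^{-\eps/5}$. By~\eqref{dB}, Markov's inequality and the Borel--Cantelli lemma, eventually $L_n<n^{d_B-\eps/6}$ along the powers of $2$. Since $L_n$ is nondecreasing, the theorem holds with $\delta=\eps/7$.
\end{proof}

For $v\in S$, let $B_v$ be the event that there are two open paths from $v$ to the complement of $S^*$ that share only $v$. Then $\PP(B_v)\asymp\rho(s)$, and $B_v$ holds for every $v\in S$ on an admissible path. Let $\Ma(Q)$ be the number of sites $v\in Q$ for which $B_v$ holds.

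Fix $\upsilon\in(0,1)$, to be chosen later. A square $Q$ of the tree is \emph{lossy} if it has three children, each of mass at least $\upsilon\,\Ma(Q)$, such that no admissible path meets all three. Let $J(v)$ be the number of lossy squares containing $v$. The following is a version of the adjusted-mass inequality of Collevecchio, Mehrabian and Wormald~\cite[Lemma~2.3]{CMW}.

\begin{lemma}\label{lem:adjusted}
Every admissible path $\gamma$ satisfies $\sum_{v\in\gamma\cap S}(1-\upsilon)^{-J(v)}\le\Ma(S)$.
\end{lemma}

\begin{proof}
Let $\Sigma(Q)$ be the corresponding sum over $\gamma\cap Q$, where only lossy squares contained in $Q$ are counted. We show that $\Sigma(Q)\le\Ma(Q)$ by induction on the level. This is clear at level $0$. If $Q$ is not lossy, both sides are sums over the children. If $Q$ is lossy, the children met by $\gamma$ have total mass at most $(1-\upsilon)\Ma(Q)$, which cancels the extra factor $(1-\upsilon)^{-1}$.
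\end{proof}

The next lemma is our source of lossy squares. We write $Q^\circ$ for the central child of $Q$.

\begin{lemma}\label{lem:fork}
There are $c_0,c_1>0$ with the following property. Every square $Q$ of the tree, of side $Mt$, has three children $D_0,D_1,D_2$ and an event $F(Q)$, determined by the sites of $Q\setminus Q^\circ$, such that for all $v\in Q^\circ$:
\begin{enumerate}[(a)]
\item $\PP(F(Q)\cap B_v\mid\xi)\ge c_1\PP(B_v\mid\xi)$, where $\xi$ is the configuration off $Q\setminus Q^\circ$;
\item on $F(Q)$, no admissible path meets all of $D_0,D_1,D_2$;
\item on $F(Q)\cap B_v$, we have $\Ma(D_i)\ge c_0m(t)$ for $i=0,1,2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We build three horizontal lanes that are joined at their left ends in a dead end. Each lane can be traversed only once, and a path that enters the dead end by one lane must leave by another.

\medskip\noindent\emph{The event.}
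Use coordinates in which $Q=[-70,31]^2$, the children of $Q$ are the unit squares of the integer grid, and no site lies on a grid line. Then $Q^\circ=[-20,-19]^2$. Put $T=[-2,10]\times[-1,22]$.

For $i=0,1,2$, let $\lambda_i$ be the lowest open horizontal crossing of $R_i=[0,10]\times[7i,7i+2]$. A \emph{drop} in a rectangle is a path in it from its top side to $\lambda_i$, all of whose sites except the last lie above $\lambda_i$. The last site is its \emph{foot}. A drop is open, or closed, if all its sites other than the foot are.

Let $H_i$ be the event that $\lambda_i$ exists and the following hold, \emph{with heights measured from $7i$}.
\begin{enumerate}[(1)]
\item There are closed drops in $[1,2]\times[0,8]$ and $[8,9]\times[0,8]$. There is a closed horizontal crossing (a \emph{wall}) of $[0,10]\times[7,8]$ if $i<2$, and of $[-2,10]\times[7,8]$ if $i=2$.
\item There are open drops in $[0,1]\times[0,3]$ and $[9,10]\times[0,3]$. There are open horizontal crossings of $[-1,1]\times[2,3]$ and $[9,31]\times[2,3]$ (the left and right \emph{leads}).
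\item There are open drops in $[4,5]\times[0,5]$ and $[5,6]\times[0,5]$. Each of the first two rings of width $1$ around $[4,6]\times[4,5]$ contains an open circuit surrounding that rectangle.
\item At least $c_0m(t)$ sites $u$ of $D_i:=[4,5]\times[4,5]$ have two open paths, sharing only $u$, to the boundary of $[2,8]\times[2,7]$.
\end{enumerate}
Returning to absolute heights, let $H_{-1}$ be the event that there are closed horizontal crossings of $[-2,10]\times[-1,0]$ and $[0,10]\times[0,1]$, and a closed vertical crossing of $[1,2]\times[-1,1]$. The crossing of $[0,10]\times[0,1]$ is also called a wall.

Let $F_0$ be the event that $H_{-1},H_0,H_1,H_2$ hold, that $[-2,-1]\times[-1,22]$ has a closed vertical crossing, and that $[-1,0]\times[2,17]$ has an open vertical crossing (the \emph{bar}). Among these requirements only the right leads involve sites outside $T$, so $F_0$ is increasing in those sites.

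The children of $Q$ other than $Q^\circ$ form $50$ concentric rings, numbered outwards. Let $F_1$ be the event that rings $1,2,49,50$ each contain an open circuit around $Q^\circ$, and that the disjoint rectangles $[-70,-20]\times[-20,-19]$ and $[-20,-19]\times[-70,-20]$ have open crossings in the long direction. We put $F(Q)=F_0\cap F_1$.

\medskip\noindent\emph{The event $F_0$ has probability at least $c$.}
The number of sites counted in (4) has mean at least $cm(t)$. By Lemma~\ref{lem:second} and the Paley--Zygmund inequality, (4) has probability at least $c$ if $c_0$ is small.

By (F1), with probability at least $c$ the event $H_{-1}$ holds and $[0,10]\times[1,2]$ has an open horizontal crossing, so that $\lambda_0$ exists. Now suppose that $H_{-1},\dots,H_{i-1}$ hold and that $\lambda_i$ exists. The only paths in these earlier events that enter $R_i$ are closed. They are joined to the bottom of $R_i$ by closed paths with horizontal coordinate in $[0,10]$, so they lie below $\lambda_i$. The earlier events are therefore determined by the sites of $R_i$ on or below $\lambda_i$ and the sites of height less than $7i$.

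Condition on these sites and refresh at $\lambda_i$. In the refreshed configuration, ask for (1)--(4) with each drop replaced by a vertical crossing of its rectangle. If $i<2$, ask also for an open horizontal crossing of the upper half of $R_{i+1}$. The open and the closed requirements concern disjoint sets of sites, so by (F1) they all hold with probability at least $c$. Stopping the vertical crossings at $\lambda_i$ gives drops in the original configuration. Thus $H_i$ holds, and $\lambda_{i+1}$ exists if $i<2$.

It follows that $H_{-1}\cap\dots\cap H_2$ has probability at least $c$. This event is decreasing in the sites of $[-2,-1]\times[-1,22]$ and increasing in those of $[-1,0]\times[2,17]$. Applying Harris' inequality in each of these rectangles, conditionally on all other sites, gives $\PP(F_0)\ge c$.

\medskip\noindent\emph{Proof of (a).}
Let $U$ be the event that there are two open paths from $v$ to ring $3$ sharing only $v$, and two disjoint open paths from ring $48$ to the complement of $S^*$. It depends on no site of rings $4,\dots,47$, and $B_v\subseteq U$.

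Conversely, suppose that $U\cap F_1$ holds and delete a site $z\ne v$. We have a pair of inner paths, a pair of inner circuits, a pair of long crossings, a pair of outer circuits and a pair of outer paths. One member of each pair avoids $z$, and these five connect $v$ to the complement of $S^*$. By Menger's theorem $B_v$ holds.

The events $U$ and $F_1$ are increasing and do not depend on the sites of $T$. Condition on $\xi$ and on the sites of $T$, apply Harris' inequality, and average over the sites of $T$. This gives
\[
\PP(F(Q)\cap B_v\mid\xi)\ge\PP(F_0\cap F_1\cap U\mid\xi)\ge\PP(F_0)\,\PP(F_1)\,\PP(U\mid\xi)\ge c_1\PP(B_v\mid\xi).
\]

\medskip\noindent\emph{Proof of (b).}
Let $C_i=[0,10]\times[7i,7i+8]$, and let $a_i$ and $b_i$ be the feet of the left and right closed drops in (1). By (F4), the left closed drop extends to a vertical crossing of $C_i$ whose only open site is $a_i$. Above $R_i$ this crossing stays in the column $[1,2]$, so $D_i$ lies to its right. Hence $a_i$ lies on every open horizontal crossing of $C_i$, and on every open path in $C_i$ from $D_i$ to the left side. Likewise, $b_i$ lies on every open path in $C_i$ from $D_i$ to the right side.

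Let $\gamma$ be admissible. A \emph{passage} is a subpath of $\gamma$ in the band $[0,10]\times[-1,22]$ that joins the two vertical sides of the band and touches them only at its ends. Distinct passages can share only ends.

Consider the maximal subpaths of $\gamma$ in $T$ that meet $D_0\cup D_1\cup D_2$, and let $N$ be the total number of passages in them. Closed crossings keep these subpaths away from the bottom, left and top sides of $T$. So each has both ends on the right side of $T$, and $N$ is even.

None of these passages lies below the lowest wall, because of the closed vertical crossing of $[1,2]\times[-1,1]$. Each therefore lies between two consecutive walls, crosses some $C_i$, and contains $a_i$. As $a_i$ is not on a side of the band, it belongs to at most one passage. Thus $N\le3$, and so $N\le2$.

Finally, if $\gamma$ contains a site $u\in D_i$, follow $\gamma$ from $u$ in both directions until it reaches a vertical side of the band. Both pieces stay in $C_i$. They cannot reach the same side, since they would then share $a_i$ or $b_i$. So they form a passage between the two walls that enclose $D_i$. As $N\le2$, this happens for at most two values of $i$.

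\medskip\noindent\emph{Proof of (c).}
Let $u$ be one of the sites counted in (4), and delete a site $z\ne u$. By Menger's theorem, it is enough to connect $u$ to the complement of $S^*$ by an open path avoiding $z$.

One of the two paths from $u$, one of the circuits in (3), and one of the drops in (3) avoid $z$. They join $u$ to a foot $f\ne z$ on $\lambda_i$. The open drops are disjoint, so by planarity their feet occur along $\lambda_i$ in the order of their columns. In particular, $f$ lies between the feet of the two drops in (2).

There are now two routes from $f$ to a right lead. One follows $\lambda_i$ to the right and climbs the right open drop. The other follows $\lambda_i$ to the left, reaches the bar by the left open drop and lead, and returns through another lane. The routes share only $f$, so one of them, including its whole right lead, avoids $z$.

That lead meets the circuits in rings $49$ and $50$, one of which avoids $z$. The two paths given by $B_v$ lead disjointly from this circuit to the complement of $S^*$, and one of them avoids $z$.
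\end{proof}

For $v\in S$, let $Q_j(v)$ be the square of level $j$ that contains $v$. We also need to know that few of these squares have unusually large mass.

\begin{lemma}\label{lem:heavy}
For every $\theta>0$ there are $K_0,c,C>0$ such that, for all $k$ and all $v\in S$,
\[
\PP\Big(\#\big\{1\le j\le k:\Ma(Q_j(v))>K_0\,m(M^j)\big\}\ge\theta k\ \Big|\ B_v\Big)\le Ce^{-ck}.
\]
\end{lemma}

\begin{proof}
Consider the integers $i\ge0$ with $2^i<2s$; for $k\ge1$ there are at most $8k$ of them. Shell $0$ is $\Lambda(v,1)$, and shell $i\ge1$ is $\Lambda(v,2^i)\setminus\Lambda(v,2^{i-1})$. Let $X_i$ count the sites of shell $i$ that have two arms to distance $2^{i-2}$; for $i\le2$ count all sites of the shell. Put $Z_i=X_i/m(2^i)$, so that $\E Z_i\le C$.

Let $K$ be large. If $Z_i\le2KM^j/2^i$ whenever $2^i<2M^j$, then~\eqref{growth} gives
\[
\Ma(Q_j(v))\le\sum_{i:\,2^i<2M^j}Z_i\,m(2^i)\le CK\,m(M^j).
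\]
Take $K_0=CK$. Let $W_i=\lceil\log_2(Z_i/K)\rceil$ if $Z_i>K$, and $W_i=0$ otherwise. A given $i$ violates the condition above for at most $W_i$ values of $j$. So the count in the lemma is at most $\sum_iW_i$.

We have $W_i=0$ for $i\le2$, and $\E(2^{W_i}-1)\le2\E Z_i/K\le C/K$ for all $i$. Also, $W_i$ depends only on the annulus $\Lambda(v,2^{i+1})\setminus\Lambda(v,2^{i-2})$. These annuli are disjoint as $i\ge3$ runs through a residue class $\mathcal I$ modulo $3$.

For $I\subseteq\mathcal I$, the event $B_v$ implies that two disjoint open paths cross each of the regions into which the annuli indexed by $I$ cut $\Lambda(v,s)$, the innermost pair starting at $v$ and sharing only that site. By (F2) this has probability at most $C^{|I|+1}\rho(s)$, and it is independent of $(W_i)_{i\in I}$. Hence
\[
\E\Big[\prod_{i\in\mathcal I}2^{W_i}\ \Big|\ B_v\Big]
=\sum_{I\subseteq\mathcal I}\E\Big[\prod_{i\in I}(2^{W_i}-1)\ \Big|\ B_v\Big]
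\le C(1+C/K)^{8k}.
\]
By Markov's inequality, the probability in the lemma is at most $3C\,2^{-\theta k/3}(1+C/K)^{8k}$. This decays exponentially if $K$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ell}]
Call $j\in\{1,\dots,k\}$ \emph{central} for $v$ if $Q_{j-1}(v)=Q_j(v)^\circ$. For a uniformly chosen $v\in S$, the number of central levels is Binomial$(k,M^{-2})$. So all but a fraction $e^{-ck}$ of the sites have at least $k/(2M^2)$ central levels. Fix such a site $v$.

For central $j$, the events $F(Q_j(v))$ depend on disjoint sets of sites. By Lemma~\ref{lem:fork}(a), given $B_v$ their indicators dominate independent Bernoulli$(c_1)$ variables. Put $\theta=c_1/(8M^2)$. Then at least $2\theta k$ of these events occur, except with conditional probability $e^{-ck}$.

Take $K_0$ from Lemma~\ref{lem:heavy}, and choose $\upsilon$ so that $c_0m(t)\ge\upsilon K_0m(Mt)$ for all $t$. Suppose that $B_v$ holds, $j$ is central, $F(Q_j(v))$ occurs, and $\Ma(Q_j(v))\le K_0m(M^j)$. Then $Q_j(v)$ is lossy, by Lemma~\ref{lem:fork}(b) and (c). Therefore $\PP(J(v)<\theta k\mid B_v)\le Ce^{-ck}$.

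By Lemma~\ref{lem:adjusted},
\[
\ell(S)\le(1-\upsilon)^{\theta k}\,\Ma(S)+\#\{v\in S: B_v\text{ holds and }J(v)<\theta k\}.
\]
Both terms have expectation at most $Cm(s)e^{-ck}$, and $s=M^k$.
\end{proof}

\section{Long circuits and long crossings}\label{sec:lower}

Let $Y(w,r)$ be the largest length of an open circuit in $\Lambda(w,5r)\setminus\Lambda(w,r)$ that surrounds $\Lambda(w,r)$, or $0$ if there is none. This is an increasing random variable. Write $Y_r=Y(0,r)$. Theorem~\ref{thm:lower} will follow from a statement about these circuits.

\begin{theorem}\label{thm:circuit}
There are $\eps,c>0$ such that $\PP(Y_n\ge n^{4/3+\eps})\ge c$ whenever $n$ is a sufficiently large power of $4$.
\end{theorem}

We attach a circuit to a given path as follows. Let $x,w$ be sites with $d=|x-w|\ge6r$. Say that $(x,w,r)$ is \emph{tethered} if both annuli $\{y:d-r\le|y-x|<d\}$ and $\{y:d<|y-x|\le d+r\}$ contain open circuits around $x$. This event is increasing, and its probability is bounded below in terms of $d/r$.

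\begin{lemma}\label{lem:tether}
Suppose that $(x,w,r)$ is tethered and $Y(w,r)>0$. Let $\lambda$ be a path or circuit, not necessarily open, that avoids $\Lambda(w,5r)$, meets $\Lambda(x,d-2r)$ and leaves $\Lambda(x,d+r)$. Then $\Lambda(x,d+5r)$ contains a path of length at least $Y(w,r)/2$ that meets $\Lambda(w,5r)$, has two distinct ends on $\lambda$, and is otherwise open and disjoint from $\lambda$.
\end{lemma}

\begin{proof}
Let $\sigma$ be a circuit attaining $Y(w,r)$. Each of the two circuits around $x$ passes within distance $r$ of $w$ and leaves $\Lambda(w,5r)$, so it meets $\sigma$. It also meets $\lambda$, and so contains a path from $\sigma$ to $\lambda$ whose interior avoids both. These two paths are disjoint. Join them by the longer arc of $\sigma$.
\end{proof}

We call such a path a \emph{detour}.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Choose $\eta,\delta>0$ with $(1-\eta)(4/3+\eps)>4/3+\delta$. Let $r$ be the largest power of $4$ below $n^{1-\eta}$. Then $\Lambda_n$ contains at least $cn^{2\eta}$ disjoint squares $\Lambda(w,5r)$. By Theorem~\ref{thm:circuit}, the probability that none has $Y(w,r)\ge r^{4/3+\eps}$ is at most $\exp(-cn^{2\eta})$. The first assertion follows from the Borel--Cantelli lemma.

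For the second, let $\lambda$ be the lowest open crossing of $\Lambda_n$, which exists with probability at least $c$. By Smirnov's theorem~\cite{Smirnov}, the crossing probability of a rectangle converges to a continuous function of its aspect ratio. So the probability that $\lambda$ exists but is not contained in $[-n,n]\times[-n,n-20r]$ tends to $0$. Condition on a value of $\lambda$ contained in that rectangle, and refresh at $\lambda$.

Take at least $cn^\eta$ vertical lattice lines, $100r$ apart, with abscissae in $[-n/2,n/2]$. On each, let $w$ be the highest site for which $\Lambda(w,6r)$ meets $\lambda$, and let $x$ be a site of the intersection. Then $|x-w|=6r$, and $\Lambda(w,5r)$ lies above $\lambda$.

Independently for each line, with probability at least $c$, the triple $(x,w,r)$ is tethered and $Y(w,r)\ge r^{4/3+\eps}$. So with probability tending to $1$ this happens on some line, and Lemma~\ref{lem:tether} gives a detour. Apart from its ends, the detour lies in $\Lambda_n$ above $\lambda$, so it is open in the original configuration. Substituting it for the part of $\lambda$ between its ends gives a crossing of length at least $r^{4/3+\eps}/2>n^{4/3+\delta}$.
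\end{proof}

It remains to prove Theorem~\ref{thm:circuit}. Put
\[
y(r)=r^{-4/3}\,\E Y_r>0 .
\]
We show that $y$ grows polynomially. Damron, Hanson and Sosoe~\cite{DHS1,DHS3} shorten an extremal path by means of rare detours at many scales. We use rare detours to lengthen it. They come from the next lemma.

\begin{lemma}\label{lem:snake}
There is $c_2>0$ with the following property. For every large integer $q$ there is $p(q)>0$ such that, for every integer $s\ge1$, some increasing event $G$ determined by $\Lambda_{5qs}$ satisfies
\[
\PP(G)\ge p(q)\qquad\text{and}\qquad (qs)^{-4/3}\,\E[Y_{qs}\mathbf 1_G]\ge c_2\,q^{2/3}\,y(s)\,\PP(G).
\]
\end{lemma}

\begin{proof}
In the square grid $20s\Z^2$, choose a cycle $w_1,\dots,w_N$ that surrounds the origin, lies in $A(0;2qs,4qs)$, and has $N\ge cq^2$ vertices. A square loop with one side replaced by a comb will do. Let $P_i$ be the smallest rectangle containing $\Lambda(w_i,s)$ and $\Lambda(w_{i+1},s)$, with indices modulo $N$. Let $G$ be the event that every $Y(w_i,s)$ is positive and every $P_i$ has an open crossing in the long direction. By (F1), $\PP(G)\ge c^N$.

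On $G$, let $\sigma_i$ attain $Y(w_i,s)$. The crossing of $P_i$ contains a path from $\sigma_i$ to $\sigma_{i+1}$ whose interior lies outside both circuits. These paths are disjoint, because $P_{i-1}\cap P_i=\Lambda(w_i,s)$ lies inside $\sigma_i$. Joining them by the longer arc of each $\sigma_i$ gives an open circuit that follows the chosen cycle around $\Lambda_{qs}$. So $Y_{qs}\ge\frac12\sum_iY(w_i,s)$ on $G$. Harris' inequality now gives $\E[Y_{qs}\mathbf 1_G]\ge\frac12N\,\E Y_s\,\PP(G)$.
\end{proof}

From now on $\lambda$ is the innermost circuit of Lemma~\ref{lem:hit}. Let $a,b\ge10$ be integer constants. For an integer $r\ge1$ put $R=ar$. A point $x$ of the grid $3bR\,\Z^2$ with $5n/2\le|x|\le7n/2$ is an \emph{$r$-dock} if
\begin{enumerate}[(i)]
\item $\lambda$ meets $\Lambda(x,R)$;
\item for some site $w$ with $|w-x|=3R$, the square $\Lambda(w,6r)$ lies strictly outside $\lambda$;
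\item $\lambda\cap\Lambda(x,4R)$ is contained in a single arc of $\lambda$ that lies in $\Lambda(x,bR)$.
\end{enumerate}
We call $\Lambda(x,bR)$ the \emph{territory} of the dock, and we choose one site $w=w(x)$ as in (ii) by a fixed rule. All of this is determined by $\lambda$. Distinct $r$-docks have disjoint territories. Let $N_r$ be the number of $r$-docks.

\begin{lemma}\label{lem:docks}
The constants $a,b$ can be chosen so that, whenever $100abr\le n$,
\[
\E N_r\ge c(n/r)^{4/3}\qquad\text{and}\qquad\E N_r^2\le C(n/r)^{8/3}.
\]
\end{lemma}

\begin{proof}
Fix a grid point $x$ with $5n/2\le|x|\le7n/2$. By Lemma~\ref{lem:hit}, (i) has probability at least $c(R/n)^{2/3}$, where $c$ does not depend on $a$ or $b$. On (i), the circuit $\lambda$ and a closed path given by (F4) provide three arms across $A(x;2R,n/4)$.

Suppose that (i) holds and (iii) fails. Then two disjoint maximal arcs of $\lambda$ in $\Lambda(x,bR)$ reach $\Lambda(x,4R)$. So $A(x;5R,bR)$ has four disjoint open crossings as well as a closed one. By (F3), the probability of this case is at most
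\[
\pi_4(5R,bR)\,\pi_3(2bR,n/4)\le Cb^{-7/12}(R/n)^{2/3}.
\]

Suppose next that (i) holds and (ii) fails. Split $\lambda$ into two arcs $\lambda',\lambda''$ at a site in $\Lambda(x,R)$ and a site outside $\Lambda(x,n/4)$. The square curve $\Gamma=\{z\in\mathbb R^2:|z-x|=3R\}$ separates these two sites. The closed exterior of $\lambda$ in the sphere is a disc, so some component of its intersection with $\Gamma$ meets both $\lambda'$ and $\lambda''$. That component contains a point $z$ equidistant from the two arcs. The common distance is at most $7r$, since otherwise a site of $\Gamma$ nearest to $z$ would satisfy (ii).

Place $24a$ sites along $\Gamma$ at spacing $r$. Both arcs come within $8r$ of one of them, say $z'$, and their ends are at distance at least $2R$ from $z'$. So $A(z';9r,R)$ has four disjoint open crossings and, by (F4), a closed one. The probability of this case is at most
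\[
24a\,\pi_4(9r,R)\,\pi_3(5R,n/4)\le Ca^{-1/4}(R/n)^{2/3}.
\]

For large $a$ and $b$, the point $x$ is therefore a dock with probability at least $c(R/n)^{2/3}$. Fix such $a,b$. Summing over $x$ gives the first bound.

For the second, consider two grid points at distance $d>0$. As in Lemma~\ref{lem:second}, the probability that both satisfy (i) is at most $C(r/d)^{4/3}(d/n)^{2/3}$. The sum over all pairs, together with the diagonal terms, is at most $C(n/r)^{8/3}$.
\end{proof}

Fix a power of two $K\ge100ab$.

\begin{lemma}\label{lem:attach}
There is $c_3>0$ with the following property. Let $r_1,\dots,r_J$ be positive integers with $r_1\le n/K$ and $r_{j+1}\le r_j/K$. For each $j$ let $G_j$ be an increasing event determined by $\Lambda_{5r_j}$, and suppose that $\sum_{j<J}\PP(G_j)\le1/8$. Then
\[
y(n)\ge c_3\sum_{j=1}^Jr_j^{-4/3}\,\E[Y_{r_j}\mathbf 1_{G_j}].
\]
\end{lemma}

\begin{proof}
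Condition on $\lambda$ and refresh at $\lambda$. The following definitions refer to the refreshed configuration. An $r_j$-dock $x$ is \emph{marked} if the translate of $G_j$ by $w(x)$ occurs. It is \emph{blocked} if its territory meets that of a marked $r_i$-dock with $i<j$. It is \emph{used} if it is marked and not blocked, $Y(w(x),r_j)>0$, and $(x,w(x),r_j)$ is tethered. Used docks have disjoint territories.

For each used $r_j$-dock $x$, Lemma~\ref{lem:tether} gives a detour in $\Lambda(x,4ar_j)$. Apart from its ends it lies outside $\lambda$, so it is open in the original configuration. By (iii), its ends are joined by an arc of $\lambda$ within the territory of $x$. Replace all these arcs by the corresponding detours. The changes take place in disjoint squares contained in $\Lambda_{5n}\setminus\Lambda_n$, so the result is an open circuit that still surrounds $\Lambda_n$. Thus, with $Y_n$ evaluated in the original configuration,
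\begin{equation}\label{splice}
Y_n\ge\frac12\sum_{j=1}^J\ \sum_{\text{used $r_j$-docks }x}Y(w(x),r_j).
\end{equation}

Fix an $r_j$-dock $x$. Its territory meets the territories of at most four $r_i$-docks for each $i<j$. So it is blocked with probability at most $4\sum_{i<j}\PP(G_i)\le1/2$.

By (ii), the mark of an $r_i$-dock depends only on sites at distance more than $r_i$ from $\lambda$. The variable $Y(w(x),r_j)$, the mark of $x$ and its tether depend only on $\Lambda(x,4ar_j)$. This square lies within distance $5ar_j$ of $\lambda$, and $5ar_j<r_i$ for $i<j$. So these three are jointly independent of the event that $x$ is blocked.

By Harris' inequality, the conditional expectation of the contribution of $x$ to~\eqref{splice} is therefore at least $c\,\E[Y_{r_j}\mathbf 1_{G_j}]$. Averaging over $\lambda$ and using Lemma~\ref{lem:docks} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:circuit}]
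Choose a large power of two $q$ with $c_2c_3q^{2/3}\ge16$. Put $J_0=\lceil1/p(q)\rceil$, and define $h$ by $2^h=qK^{J_0}$. Let $n=2^k$ with $k\ge h$. For $j\le J_0$ let $r_j=n/K^j$, and let $G_j$ be the event of Lemma~\ref{lem:snake} with $s=r_j/q$.

Let $J\le J_0$ be the first index for which $\sum_{j\le J}\PP(G_j)>1/8$. Lemmas~\ref{lem:snake} and~\ref{lem:attach} give
\[
y(2^k)\ge c_2c_3\,q^{2/3}\sum_{j\le J}y(r_j/q)\,\PP(G_j)\ge2\min_{k-h\le i<k}y(2^i).
\]
By induction $y(2^k)\ge c\,2^{k/h}$ for all $k\ge0$. In other words,
\begin{equation}\label{mean}
\E Y_r\ge c\,r^{4/3+1/h}\qquad\text{whenever $r$ is a power of two.}
\end{equation}

Now let $r\ge K$ be a power of two and let $n=r^2$. Apply~\eqref{splice} with $J=1$, $r_1=r$ and $G_1$ the sure event, and let $Z$ be the sum on its right-hand side. The proof of Lemma~\ref{lem:attach} shows that $\E Z\ge c\,r^{4/3}\,\E Y_r$.

Given $\lambda$, the variable $Z$ is a sum of $N_r$ independent terms, each at most a copy of $Y_r$. Since $Y_r\le Cr^2$, Lemma~\ref{lem:docks} and~\eqref{mean} give
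\[
\E Z^2\le\E N_r^2\,(\E Y_r)^2+Cr^2\,\E N_r\,\E Y_r\le C\big(r^{4/3}\,\E Y_r\big)^2 .
\]
By the Paley--Zygmund inequality, with probability at least $c$ we have
\[
Y_n\ge Z/2\ge c\,r^{8/3+1/h}=c\,n^{4/3+1/(2h)}.
\]
The theorem follows with $\eps=1/(3h)$.
\end{proof}

\end{document}
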